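\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bt}{\mathbf t}
\newcommand{\bv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\olog}{\omega_{\log}}
\newcommand{\cc}[1]{\Big\langle\!\!\Big\langle #1\Big\rangle\!\!\Big\rangle}

\title[The Landau--Ginzburg/Calabi--Yau correspondence]{The Landau--Ginzburg/Calabi--Yau correspondence for weighted hypersurfaces, in all genera and all sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Landau--Ginzburg/Calabi--Yau correspondence for every nondegenerate quasi-homogeneous polynomial of Calabi--Yau type in at least three variables and every admissible group of diagonal symmetries. It holds in all genera and for all insertions, including broad ones, with no convexity, Gorenstein or semisimplicity assumption. The two phases appear as summands of one theory on a master space, and the invertibility of a Seidel operator forces these summands to be Galois conjugate.
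\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Witten's gauged linear $\sigma$-model (GLSM) \cite{Wit} attaches to a quasi-homogeneous polynomial $Q$ a gauge theory with superpotential $W=pQ(x)$. For one sign of the level of the moment map, the model describes curves in the hypersurface $Q=0$. For the other sign, it describes the Landau--Ginzburg theory of $Q$. Witten argued that for a Calabi--Yau hypersurface the two theories are analytic continuations of each other. Tian and Xu \cite{TX} constructed correlation functions of this model over a fixed curve, with broad states, and named a proof of this Landau--Ginzburg/Calabi--Yau correspondence as a goal of the mathematical GLSM. We prove the correspondence here.

Let $Q\in\C[x_1,\dots,x_N]$, $N\ge3$, be a nondegenerate quasi-homogeneous polynomial in the sense of \cite{FJR}. Let $d_1,\dots,d_N$ be its weights, with greatest common divisor $1$, and assume that its degree is
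\begin{equation}\label{CY}
d=d_1+\dots+d_N .
\end{equation}
Let $G$ be a finite group of diagonal symmetries of $Q$ containing $J=(e^{2\pi i d_j/d})_j$. These data define an orbifold
\[
X=\big[\{Q=0\}/(G/\langle J\rangle)\big],\qquad \{Q=0\}\subset\PP(d_1,\dots,d_N).
\]
We write $H_+$ for the Chen--Ruan cohomology of $X$, and $H_-$ for the state space of the Fan--Jarvis--Ruan--Witten (FJRW) theory of $(Q,G)$. Each theory has a fundamental solution $S_\sigma(z)$, which records genus zero, and an ancestor potential $\mc A_\sigma$, which records all genera. Both depend on an even state $\sigma$. Our main theorem is the following; Theorem \ref{main} gives its precise form.

\begin{thm}\label{intro1}
There is a degree-preserving symplectic isomorphism $U\colon H_+[z,z^{-1}]\to H_-[z,z^{-1}]$ with the following property. After analytic continuation and a change of variables $\sigma_+\leftrightarrow\sigma_-$, the operator $R=S_{\sigma_-}US_{\sigma_+}^{-1}$ has no pole at $z=0$, and
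\[
\mc A^{\rm FJRW}_{\sigma_-}=\widehat R\,\mc A^{\rm GW}_{\sigma_+}.
\]
\end{thm}

The first assertion says that $U$ identifies Givental's Lagrangian cones. The second says that the quantization of $U$ identifies the potentials of all genera. This is the formulation of Witten's prediction conjectured by Chiodo and Ruan \cite{CR1,CR3}.

We define FJRW invariants by cosection localization. In narrow sectors this is the definition of Chang--Li--Li \cite{CLL}, who proved that it agrees with the analytic one. In broad sectors we follow Kiem--Li \cite{KL2}, but represent states on a resolution of $Q^{-1}(0)$ in place of intersection homology. We neither use nor prove a comparison with the analytic cycles in broad sectors, and we do not compute $U$. The following consequence involves narrow invariants only.

\begin{cor}\label{intro2}
Let $X\subset\PP^{N-1}$ be a smooth hypersurface of degree $N\geq3$, and let $G=\langle J\rangle$. Then Theorem \ref{intro1} restricts to a correspondence, in all genera, between the ambient Gromov--Witten theory of $X$ and the narrow FJRW theory.
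\end{cor}

In genus zero and narrow sectors, the correspondence was proved for the quintic by Chiodo--Ruan \cite{CR1}, for Gorenstein weighted projective spaces by Chiodo--Iritani--Ruan \cite{CIR}, and for Fermat polynomials with larger groups by Lee--Priddis--Shoemaker \cite{LPS}. Guo--Ross \cite{GR} proved genus one for the quintic. Results in all genera were obtained for certain quotients with semisimple quantum cohomology \cite{KS,IMRS} and for the Fermat cubic \cite{LSZ}. These proofs compute both sides. For general weights and broad insertions no such computation is available, and to our knowledge Theorem \ref{intro1} is new there even in genus zero.

Our proof computes neither side. We use the master space of the Mixed-Spin-P fields of Chang--Li--Li--Liu \cite{CLLL1,CLLL2}, extended to arbitrary $(Q,G)$ and to broad states. It has a $\C^*$-action, with parameter $\lambda$, whose fixed loci are the two phases and one point. Its correlation functions are Laurent polynomials in two Novikov variables, and localization splits them into three summands. The Seidel operator and its inverse have no poles at $\lambda=0$. Its eigenvalues on the three summands begin with $\lambda$, $\lambda^{-1}$ and $\lambda^0$. The norm of the first eigenvalue must be a unit, and this is possible only if the second is one of its Galois conjugates. Hence analytic continuation carries one phase to the other.

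Several ingredients come from earlier work. Localization is packaged into an $R$-matrix as in Givental \cite{Giv} and Coates--Givental--Tseng \cite{CGT}; Chang--Guo--Li \cite{CGL} did this for Mixed-Spin-P fields of the quintic. We use Seidel's operator \cite{Sei} in Iritani's form \cite{Ir1}. The comparison of summands on a master space, and across the sheets of a spectral cover, is in the spirit of \cite{Ir2,KKPY}. For the quintic, broad nodes are removed by a vanishing theorem of Chang--Li \cite{CL}. In general they have to be kept, and Lemma \ref{diag} shows how to cut them.

Section \ref{s2} introduces the moduli spaces, and Section \ref{s3} the correlation functions. In Section \ref{s4} we deduce the main theorem from two propositions, which are proved in Sections \ref{s5} and \ref{s6}. Section \ref{s7} constructs the virtual cycles and proves compactness.

Among recent related works, Chang--Guo--You--Zhang \cite{CGYZ} apply Mixed-Spin-P fields to the conifold gap in both phases, and Tang--Yan \cite{TY} study the genus one correspondence in the B-model.

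\section{The Master Space and Its Fields}\label{s2}

\subsection{The targets}
Let $\Gamma\subset(\C^*)^N$ be generated by $G$ and the subgroup $\C^*=\{(s^{d_j})_j\}$. It scales $Q$ by a character $\chi$ with kernel $G$. Choose a character $\theta$ of $\Gamma$ which restricts to the identity of $\C^*$. Let $\Gamma\times\C^*$ act by
\[
(\gamma,s)\cdot(x,p,\mu,\nu)=(\gamma x,\ \chi(\gamma)^{-1}p,\ \theta(\gamma)s\mu,\ s\nu).
\]
The \emph{master space} is the smooth separated Deligne--Mumford stack
\begin{equation}\label{master}
M=\big[\{(x,\mu)\ne0,\ (p,\nu)\ne0,\ (\mu,\nu)\ne0\}\,/\,\Gamma\times\C^*\big],
\end{equation}
with the function $W=pQ(x)$. The torus $T=\C^*$ scales $\mu$, and $\lambda$ denotes its equivariant parameter. The fixed locus has three components.
\begin{itemize}
\item $Y_+=\{\mu=0\}$ is a line bundle over $[(\C^N\smallsetminus0)/\Gamma]$, and the critical locus of $W|_{Y_+}$ is $X$. The normal weight is $1$.
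\item $Y_-=\{\nu=0\}=[\C^N/G]$. The normal weight is $-1$.
\item $Y_0=\{x=p=0\}=B\ker\theta$. The normal weights are $-d_1,\dots,-d_N,d$. They add up to zero by \eqref{CY}.
\end{itemize}
For $k\in\mathbb Z$, let $E_k\to\PP^1$ be the bundle with fibre $M$ obtained by twisting $\mu$ by $\mc O(-k)$.

\subsection{Fields}
Let $C$ be a marked twisted curve \cite{AV}, with sections of its marking gerbes. A \emph{field} in $M$ is a representable principal $\Gamma\times\C^*$-bundle on $C$, together with sections
\[
x_j\in H^0(L_j),\quad p\in H^0(L_\chi^{-1}\otimes\olog),\quad \mu\in H^0(\mc U),\quad \nu\in H^0(\mc N)
\]
of the associated line bundles, satisfying the conditions in \eqref{master} at every point. Here $\mc U=L_\theta\otimes\mc N$. A field in $E_k$ includes a map $C\to\PP^1$, and $\mc U$ is twisted by $\mc O(-k)$. Fields in $Y_\pm$ and $Y_0$ are defined by omitting the coordinates which vanish there. The residue trivializes $\olog$ at a marking, so a field in $Y$ has evaluations in the inertia stack $IY$.

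A field is \emph{critical} if $dW$ vanishes along it. The reduced critical locus of $M$ or $E_k$ is the union of the proper stacks
\[
Z_1=\{p=Q(x)=0\},\qquad Z_2=\{x=0\}.
\]
Let $B$ be the coarse space of $Z_1$, with an ample line bundle $\mc O_B(1)$. Collapsing $Z_2$ onto $Z_1\cap Z_2$, we obtain from a critical field a map $h\colon C\to B$. Fix a sufficiently divisible integer $r>0$. A critical field also gives a section
\[
\eta=(p\mu^d/\nu^d)^r\quad\text{of}\quad\PP\big(h^*\mc L\otimes\olog^{r}\oplus\mc O\big),
\]
where $\mc L=\mc O(-kdr)$ for $E_k$, and $\mc L$ is trivial for $M$. Let $\mc Z$ be the line bundle in which $(p\mu^d)^r$ takes values. On a component where $\eta\equiv0$ we have $\mc Z=h^*\mc L\otimes\olog^r$. On any other component $\deg\mc Z\ge0$. For a fixed large $c$, we call a critical field \emph{stable} if
\[
\mc P=\olog\otimes\mc Z^{3}\otimes h^*\mc O_B(c)
\]
is ample. In $Y_+$ the stable critical fields are the stable maps to $X$. In $Y_-$ they are the stable spin curves of FJRW theory, with $x=0$.

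\begin{thm}\label{proper}
For each of our targets, the reduced stack $\mc M^{\rm c}$ of stable critical fields with given genus, number of markings and degrees is a proper Deligne--Mumford stack.
\end{thm}

The proof is in Section \ref{s7}. We record the degrees of a field by
\[
a=\deg\mc U,\qquad b=\deg(\mc U\otimes\mc N^d).
\]

\begin{lemma}\label{degrees}
A stable critical field in $M$ has $a\ge0$. If $p\equiv0$ then $b=a$, and otherwise $b\ge-\deg\olog$.
\end{lemma}

\begin{proof}
The bundle $\mc U$ is ample on $Z_1$ and trivial on $Z_2$, and $\mc N$ is trivial on $Z_1$. This gives the first two claims. On a component with $p\not\equiv0$ we have $b+\deg\olog=\deg(L_\chi^{-1}\otimes\olog)\ge0$. Suppose such components exist, and let $C'$ be a connected component of the union of the others. Then $\deg\olog|_{C'}\ge0$, unless $C'$ is an unmarked rational tree attached at one node. At that node $\mu\ne0$, so $\mc U$ has no monodromy there. Hence $\deg\mc U|_{C'}$ is an integer, and it is positive by stability. So $b+\deg\olog\ge0$ on $C'$ in every case.
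\end{proof}

\section{Definition of the Correlation Functions}\label{s3}

Cohomology has complex coefficients and is $\mathbb Z/2$-graded. We suppress Koszul signs, and all deformation parameters are even. Degrees are half of the real degrees, and $\deg z=\deg\lambda=1$.

\subsection{Virtual cycles}
Let $Y$ be one of our targets and let $w=\sum_iW(y_i)$ on $(IY)^n$. Let $Y'\to(IY)^n$ be a morphism along which $w$ vanishes. To a cycle $\xi$ on $Y'$ we attach in Section \ref{s7} a cosection localized virtual cycle
\[
[\mc M]_\xi\in A_*\big(\mc M^{\rm c}\times_{(IY)^n}Y'\big).
\]
Let $\delta\to IY\times IY$ be the graph of the involution which inverts the monodromy and sends $p$ to $-p$.

\begin{prop}\label{cycles}
These cycles have the following properties.
\begin{enumerate}
\item They commute with proper push-forward and Gysin pull-back in $Y'$, and with products.
\item The pull-back of $[\mc M]_\xi$ along a gluing map of twisted curves is the cycle attached to $\xi\times\delta$ on the moduli space of cut curves.
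\item Let $V\to(IY)^n$ be integral, with $w|_V\neq0$, and let $\xi$ be the divisor of $w|_V$. Then $[\mc M]_\xi=0$.
\item For smooth $Y'$, the cycle $[\mc M]_{[Y']}$ satisfies the virtual localization formula. Properties (1) and (3) also hold for the fixed loci.
\end{enumerate}
\end{prop}

\subsection{The state spaces}
Let $F$ be $Y_+$, $Y_-$ or $Y_0$. To each sector $F_\gamma$ of $IF$ we attach a smooth proper stack $X_\gamma$, a vector bundle $\tilde X_\gamma\to X_\gamma$, and a proper map $\tilde X_\gamma\to F_\gamma$ along which $W=0$.
\begin{enumerate}
\item[(a)] Consider the sectors of $Y_0$, the narrow sectors of $Y_-$, and the sectors of $Y_+$ with $\chi(\gamma)\ne1$. They are proper and $W$ vanishes on them. Take $\tilde X_\gamma=X_\gamma=F_\gamma$.
\item[(b)] For a sector of $Y_+$ with $\chi(\gamma)=1$, take $\tilde X_\gamma=\{Q=0\}$ and $X_\gamma=\{Q=p=0\}$.
\item[(c)] Let $[\C^{N_\gamma}/G]$ be a broad sector of $Y_-$. Its weighted blow-up is
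\[
\big[\big((\C^{N_\gamma}\smallsetminus0)\times\C\big)/(G\times\C^*)\big],\qquad (u,s)\mapsto s\cdot u .
\]
Inside it, take $\tilde X_\gamma=\{Q(u)=0\}$ and $X_\gamma=\{Q(u)=s=0\}$.
\end{enumerate}
To insert $\alpha\in H^*(X_\gamma)$ at a marking, we take the corresponding factor of $\xi$ to be $[\tilde X_\gamma]$ and integrate the pull-back of $\alpha$. As usual \cite{AGV,Ts}, integrals are multiplied by the orders of the isotropy groups at the markings, and $\psi$-classes come from the coarse curve.

In case (c), a class restricted from the weighted projective stack inserts as zero, by Proposition \ref{cycles}(3). So in this case we keep only the primitive cohomology. Let $H_F$ be the sum of the resulting spaces. For $Y_+$ it is $H_+=H^*(IX)$. For $Y_-$ it is the FJRW state space $H_-$; see \cite{CR2}. The main theorem of \cite{CR2} says that $H_+\cong H_-$ as graded spaces. In particular both are spanned by a unit $\one$ and by classes of positive degree.

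\begin{lemma}\label{diag}
There is a perfect pairing on $H_F$, on each sector a multiple of the Poincar\'e pairing, with the following property. In any integral against a virtual cycle, the constraint $\delta$ at two markings may be replaced by the insertion $\sum\phi\otimes\phi^\vee$ of dual bases.
\end{lemma}

\begin{proof}
Case (a) is the K\"unneth formula. In case (b), let $V$ be the space of triples $(x,p,p')$, mapped to $((x,p),(x,p'))$. Then $w|_V=(p+p')Q(x)$, whose divisor is $\delta+\tilde X_\gamma\times_{X_\gamma}\tilde X_\gamma$.

In case (c), let $V$ be the space of triples $(u,s,s')$, mapped to $(s\cdot u,s'\cdot u)$. Then $w|_V=(s^d+s'^d)Q(u)$. Its divisor consists of $\tilde X_\gamma\times_{X_\gamma}\tilde X_\gamma$ and of $d$ components $s'=\zeta s$. Since $J\in G$, each of the latter maps properly and birationally onto $\delta$.

By Proposition \ref{cycles}(1) and (3), we may therefore replace $\delta$ by $\tilde X_\gamma\times_{X_\gamma}\tilde X_\gamma$, with coefficient $-1$ in case (b) and $-1/d$ in case (c). This is the Gysin pull-back of $\tilde X_\gamma\times\tilde X_\gamma$ along the diagonal of $X_\gamma$, to which the K\"unneth formula applies.
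\end{proof}

\subsection{The two phases}\label{phases}
In case (b), Proposition \ref{cycles}(3) lets us replace $[\tilde X_\gamma]$ by $-[\{p=0\}]$. The cycle then becomes that of stable maps with $p$-fields. By Chen--Janda--Webb \cite{CJW}, this is the Gromov--Witten virtual cycle of $X$ times $(-1)^{\operatorname{rank}R\pi_*L_\chi}$. So the theory of $Y_+$ is the Gromov--Witten theory of $X$, up to three normalizations:
\begin{itemize}
\item a rescaling of the sectors;
\item a translation of $\sigma$ by a class in $H^2(X)$;
\item multiplication of the genus $g$ invariants by $c^{g-1}$ and of the pairing by $c^{-1}$.
\end{itemize}
Such changes are absorbed by $U$ in Theorem \ref{intro1}, and we ignore them.

The theory of $Y_-$ is FJRW theory, as defined in the Introduction, up to normalizations of the same kind. A multiple $\one$ of the class of the sector $J$ is a flat unit. Indeed, the push-forwards of the $L_j$ to the coarse curve are pulled back along the map forgetting a $J$-marking, and hence so is the virtual cycle. With Lemma \ref{diag}, this shows that multiplication by $\one$ is idempotent. It is the identity provided that the form $\langle\one,\alpha,\beta\rangle_0$ is nondegenerate, which is clear in narrow sectors.

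In a broad sector, the three-pointed moduli space is $\delta$, up to a gerbe. By the topological description in Subsection \ref{s71}, $\langle\one,\alpha,\beta\rangle_0$ is then a nonzero multiple of the intersection number in $\C^{N_\gamma}$ of the two conical cycles, one of them pushed off $Q^{-1}(0)$ along $\overline{\nabla Q}$. This is the Seifert form on the $G$-invariant homology of the Milnor fibre. It is nondegenerate, because the Seifert form is unimodular and invariant under the finite group $G$.

In both phases, a nonzero invariant $\langle\alpha_1\psi^{k_1},\dots,\alpha_n\psi^{k_n}\rangle_g$ satisfies
\begin{equation}\label{dim}
\sum_i(\deg\alpha_i+k_i-1)=(N-5)(1-g).
\end{equation}

\subsection{The master space}
Let $\mc H=\bigoplus_FH_F[\lambda^{\pm1}]$. Let $\mf e$ be the equivariant Euler class of the normal bundle of $IF$ in $IM$. We insert $\alpha\in H_F$ in $M$ by using the map $\tilde X_\gamma\to IM$ and the class $\alpha/\mf e$. We give $\mc H$ the pairing $(\alpha,\beta/\mf e)$. By localization, the cycle $\delta$ of $M$ is the sum over $F$ of the push-forwards of $\delta/\mf e$. Hence Proposition \ref{cycles}(2) and Lemma \ref{diag} give the splitting axiom for $M$.

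Weight a field by $q_1^aq_2^b$. We tacitly adjoin $r$-th roots of $q_1,q_2$ throughout. Double brackets denote the sum over degrees and over $k$ further insertions of a background $t$, divided by $k!$. For $M$ we take
\[
t=q_2\tau ,
\]
where $\tau$ is a formal even element of $\bigoplus_FH_F$. Define $S$ by
\[
(S(z)\alpha,\beta)=(\alpha,\beta)+\cc{\frac{\alpha}{z-\psi},\beta}_0 .
\]
Let $\Omega_{g,n}$ be the ancestor correlators. They are forms on $\mc H[[z]]$, in which $z$ stands for the class $\bar\psi$ pulled back from $\overline{\mc M}_{g,n}$. The form $\Omega_{0,3}$ defines an associative product $\star$. Put $D_1=[\mu=0]$ and $D_2=[\mu=0]+d[\nu=0]$. These equivariant classes act on $\mc H$ by restriction. We write $\vartheta_i=q_i\partial/\partial q_i$.

\begin{lemma}\label{standard}
We have
\begin{gather}
\cc{a_1(\psi),\dots,a_n(\psi)}_g=\Omega_{g,n}([Sa_1]_+,\dots,[Sa_n]_+)\qquad(2g-2+n>0),\label{KM}\\
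(z+z')\cc{\frac{\alpha}{z-\psi},\frac{\beta}{z'-\psi}}_0=(S(z)\alpha,S(z')\beta)-(\alpha,\beta),\label{two}\\
z\partial_\phi S=\phi\star S,\qquad z\vartheta_iS=C_iS-SD_i .\label{QDE}
\end{gather}
Here $\partial_\phi$ is the derivative in $t$, and $C_i=D_i+\vartheta_iS_1$, where $S=1+S_1/z+\cdots$. Formulas \eqref{KM} and \eqref{two} hold for every theory with the splitting axiom, and for backgrounds $\bt(\psi)$ containing descendants.
\end{lemma}

\begin{proof}
Apply the splitting axiom to three relations on the stack of marked prestable curves with a line bundle. First, $\psi_i-\bar\psi_i$ is the divisor on which the $i$-th marking lies on a contracted rational tail. This gives \eqref{KM}, as in \cite[Appendix 2]{CG}. Its case $(g,n)=(0,3)$ gives the first equation of \eqref{QDE}. In genus zero we also have the relations \cite{LP}
\[
\psi_1+\psi_2=\sum[1|2],\qquad {\rm ev}_2^*D-{\rm ev}_1^*D=(\deg D)\psi_1-\sum(\deg_2D)[1|2].
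\]
The sums run over the divisors separating the markings $1$ and $2$, and $\deg_2$ is the degree on the side of the second marking. These give the remaining two formulas. No unit in $\mc H$ is needed.
\end{proof}

By Riemann--Roch and \eqref{CY}, the virtual dimension depends on the degrees only through $\deg\mc U+\deg\mc N=(1-\frac1d)a+\frac bd$. The correlators are therefore homogeneous if
\[
\deg q_1=1-1/d,\qquad \deg q_2=1/d,
\]
and if the degree of $\alpha\in H_F$ in $\mc H$ is increased by the age of the normal bundle.

\begin{lemma}\label{poly}
Every Taylor coefficient in $\tau$ of $\Omega_{g,n}$ or $C_i$ is a Laurent polynomial in $\lambda,q_1,q_2$. Those of $C_i$ contain no negative powers of $q_1,q_2$.
\end{lemma}

\begin{proof}
With insertions $\mf e\alpha$, each invariant is an equivariant integral over a proper stack. It is thus a polynomial in $\lambda$, and vanishes when the virtual dimension is large. Since $\deg q_i>0$, both claims follow from Lemma \ref{degrees}.
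\end{proof}

\subsection{Givental's action}\label{action}
A \emph{theory} on a space $H$ with a pairing is a collection $\Omega$ of symmetric forms $\Omega_{g,n}$ on $H[[z]]$, for $2g-2+n>0$, which vanish in total $z$-degree greater than $3g-3+n$. Write $A^\dagger(z)=A(-z)^*$, and call an invertible operator \emph{symplectic} if $A^\dagger A=1$. For a symplectic $R\in{\rm Hom}(H,H')[[z]]$, the theory $R\Omega$ is the sum over stable graphs with $\Omega$ at the vertices, $R^{-1}$ at the legs, and
\[
\frac{1-R^{-1}(z)R^{-1}(z')^*}{z+z'}
\]
at the edges. This action respects composition. It takes translation by $\mathbf a\in zH[[z]]$ to translation by $R\mathbf a$; see \cite{Giv,PPZ}.

A \emph{vacuum} of $\Omega$ is a series $\bv\in H[[z]]$ such that
\[
\Omega_{g,n+1}(\,\cdots,z\bv)=(2g-2+n)\,\Omega_{g,n}(\cdots);
\]
compare \cite{Tel}. If $\bv$ is a vacuum of $\Omega$, then $R\bv$ is a vacuum of $R\Omega$. Our theories satisfy the splitting axiom, so
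\[
\Omega_{0,j+4}(\alpha z^{j+1},\beta_1,\dots,\beta_{j+3})=(\alpha,\beta_1\star\dots\star\beta_{j+3}).
\]
Hence a vacuum is unique whenever $\star$ has a unit.

Now let $S_\sigma$ and $\Omega_\sigma$ be the fundamental solution and the ancestor theory of $Y_\pm$ at an even class $\sigma\in H_\pm$. For $X$, the Novikov variables are absorbed in $\sigma$ by the divisor equation. A \emph{chart} is a series
\[
\sigma=\ell_1\log q_1+\ell_2\log q_2+\varsigma,\qquad \varsigma\in H_\pm^{\rm even}[[q_1,q_2,\tau]],
\]
with the following properties.
\begin{enumerate}
\item For $Y_+$, each $\ell_i$ is an ample class plus a multiple of $\one$, and $\varsigma(0)$ is untwisted. For $Y_-$, all three are multiples of $\one$.
\item The series $\varsigma|_{\tau=0}$ has no component of degree strictly between $0$ and $1$.
\item The derivative $\partial\varsigma/\partial\tau$ at $\tau=0$ is generically surjective.
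\end{enumerate}
Thus a chart is a system of parameters at the large radius point of $X$, or at the origin of FJRW theory. The series $S_\sigma$ and $\Omega_\sigma$ are well defined, and by (3) they record all the invariants. Let $u$ be the coefficient of $\one$ in $\sigma|_{\tau=0}$. By \eqref{dim}:
\begin{equation}\label{bounded}
\begin{split}
&\text{modulo any power of $\tau$, $\ e^{-u/z}S_\sigma$ is a polynomial in $z^{-1}$;}\\
&\text{at $\tau=0$ it is the identity plus an operator raising degrees.}
\end{split}
\end{equation}
Likewise, at $\tau=0$ the algebra $(H_\pm,\star_\sigma)$ is local, and its maximal ideal is the part of positive degree.

Let $\bv=c(\one-\mathbf w)$, where $c$ is an invertible scalar and every term of $\mathbf w\in H_\pm[[z]]$ has positive degree. Define
\begin{equation}\label{transl}
(\Omega^{\bv}_\sigma)_{g,n}=c^{2-2g-n}\sum_k\frac1{k!}(\Omega_\sigma)_{g,n+k}(\,\cdots,z\mathbf w,\dots,z\mathbf w).
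\end{equation}
This is the expansion of the ancestor potential at $-z\bv$, and its vacuum is $\bv$. By \eqref{dim}, the sum is finite modulo any power of $\tau$. So is the inverse translation, which recovers $\Omega_\sigma$ from $\Omega_\sigma^\bv$. The equation $\mc A_{\sigma_-}=\widehat R\mc A_{\sigma_+}$ means $\Omega_{\sigma_-}=R\,\Omega_{\sigma_+}^{R^{-1}\one}$.

\section{Invariance of the Correlation Functions}\label{s4}

\begin{thm}\label{main}
There exist charts $\sigma_\pm$ of $Y_\pm$, a path in $(\C^*)^2$ tending to $q=0$ at both ends, and a degree-preserving symplectic isomorphism $U\colon H_+[z^{\pm1}]\to H_-[z^{\pm1}]$, linear over $\C[z^{\pm1}]$, with the following properties.
\begin{enumerate}
\item Every Taylor coefficient in $\tau$ of $\sigma_\pm$, $S_{\sigma_\pm}$ and $\Omega_{\sigma_\pm}$ converges near $q=0$. Those with index $+$ continue meromorphically along the path.
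\item After this continuation, $d\sigma_+$ and $d\sigma_-$ have the same kernel. The operator $R=S_{\sigma_-}US_{\sigma_+}^{-1}$ has no pole at $z=0$, and $\Omega_{\sigma_-}=R\,\Omega_{\sigma_+}^{R^{-1}\one}$.
\end{enumerate}
\end{thm}

\subsection{Two propositions}
Consider a line summand of the normal bundle of $F$, with equivariant Chern class $y$ and with age $f\in[0,1)$ on a given sector. Attach to it the Stirling series
\[
\Delta_f(y,z)=y^{f-1/2}\exp\Big(\frac{y\log y-y}{z}+\sum_{j\ge1}\frac{(-1)^{j+1}B_{j+1}(f)}{j(j+1)}\frac{z^j}{y^j}\Big),
\]
where the $B_j$ are the Bernoulli polynomials. It satisfies
\begin{equation}\label{gamma}
\Delta_f(y+z,z)=(y+fz)\,\Delta_f(y,z).
\end{equation}
Let $\Delta$ act on $H_F$ by the product of these series over the summands. It is symplectic from the pairing of $\mc H$ to that of $H_F$.

By localization, the coefficients of $S$ are rational in $z$. From now on we expand them at $z=0$. Let $\pr_\pm$ be the projections of $\mc H$ to $H_\pm$, and put
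\[
L_\pm=q_1^{-D_1/z}q_2^{-D_2/z}\,\Delta\,\pr_\pm\,S^{-1},\qquad P_\pm=S\,\pr_\pm\,S^{-1}.
\]
We drop the sign when it is irrelevant. By \eqref{two} and \eqref{QDE},
\begin{equation}\label{flat}
LL^\dagger=1,\qquad L^\dagger L=P,\qquad z\partial_\phi L=-L\circ(\phi\star),\qquad z\vartheta_iL=-LC_i .
\end{equation}
Moreover $L$ is homogeneous of degree $-1/2$. Indeed, $\sum(\deg q_i)D_i=[\mu=0]+[\nu=0]$ restricts to $y$ on $Y_\pm$, so the contributions of $\log q$ and $\log y$ cancel. We may therefore set $\lambda=1$ whenever convenient, and recover the dependence on $\lambda$ by homogeneity.

If $P$ has no pole at $z=0$, put $P_0=P|_{z=0}$ and use Kato's intertwining operator
\[
K=\big(P_0P+(1-P_0)(1-P)\big)\big(1-(P-P_0)^2\big)^{-1/2}.
\]
It is symplectic and satisfies $KP=P_0K$. Let $\Omega^P$ be the restriction of $K\Omega$ to the image of $P_0$.

\begin{prop}\label{loc}
For each sign, the following statements hold.
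\begin{enumerate}
\item $P$ is a power series in $z,q,\tau$, and $P_0=e\star$ for an idempotent $e$.
\item $L=S_\sigma^{-1}\Psi$, where $\sigma$ is a chart and $\Psi$ is a power series in $z,q,\tau$.
\item The symplectic map $\Psi K^{-1}$ from the image of $P_0$ to $H_\pm$ takes $\Omega^P$ to a theory of the form $\Omega_\sigma^\bv$.
\end{enumerate}
\end{prop}

\begin{prop}\label{conj}
Set $\tau=0$.
\begin{enumerate}
\item There is a matrix $\mathbb S$ over $\C[\lambda^{\pm1},(\lambda+z)^{-1},z,q_1^{\pm1},q_2^{\pm1}]$ such that $L_\pm(\lambda)\,\mathbb S=L_\pm(\lambda+z)$.
\item The projectors $P_{+,0}$ and $P_{-,0}$ are algebraic over $\mathbb F=\C(\lambda,q_1,q_2)$, and are Galois conjugate over $\mathbb F$.
\end{enumerate}
\end{prop}

These are proved in Sections \ref{s5} and \ref{s6}. We also need an elementary convergence lemma.

\begin{lemma}\label{conv}
Let $\mc E$ be a finitely generated module over the ring $\C\{q\}$ of convergent series. Let $\nabla$ be a $\C$-linear operator on $\mc E$ satisfying the Leibniz rule for $\vartheta=\vartheta_1+\vartheta_2$. Then every element of the completion $\widehat{\mc E}$ killed by $\nabla$ lies in $\mc E$.
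\end{lemma}

\begin{proof}
Lift $\nabla$ to an operator $\vartheta+A(q)$ on a free module $\mc F$ surjecting onto $\mc E$. Let $\mf m$ be the maximal ideal. For large $j$, the lift is bijective on $\mf m^i\mc F/\mf m^{i+1}\mc F$ for all $i\ge j$. By the method of majorants it is also bijective on $\mf m^j\mc F$. So $\nabla$ is injective on $\mf m^j\widehat{\mc E}$ and surjective on $\mf m^j\mc E$.

Write the given element as $s_0+s_1$, with $s_0\in\mc E$ and $s_1\in\mf m^j\widehat{\mc E}$. Then $\nabla s_1=-\nabla s_0$ lies in $\mc E\cap\mf m^j\widehat{\mc E}=\mf m^j\mc E$. Hence $s_1\in\mf m^j\mc E$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: the two summands are conjugate.}
At $\tau=0$, the idempotent $e$ is the unit of the image of $P_0$. Idempotents lift uniquely, so this determines $e$ to all orders in $\tau$. The equations
\[
z\partial_eP=[P_0,P],\qquad P^2=P
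\]
then determine the coefficients of $P$ recursively. The first gives their off-diagonal blocks with respect to $P_0$, and the second their diagonal blocks. In turn, $P$ determines $K$, the theory $\Omega^P$, and its unique vacuum $\mathbf u=K\Psi^\dagger\bv$.

By Lemma \ref{poly}, all these constructions are defined over $\mathbb F$. By Proposition \ref{conj}(2), the coefficients of $P,K,\Omega^P,\mathbf u$ are therefore algebraic functions, and a single conjugation takes those with index $+$ to those with index $-$. Algebraic power series converge. So this conjugation is realized by analytic continuation along a path with both ends at $q=0$. By homogeneity we can take $\lambda=1$ along the path. We choose it to avoid the poles and branch locus of $e|_{\tau=0}$; then $P$ is holomorphic along it.

\medskip
\emph{Step 2: convergence and continuation of $L$.}
Work modulo a fixed power of $\tau$. Write $\Psi_0=\Psi|_{z=0}$. By \eqref{flat},
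\begin{equation}\label{higgs}
\Psi_0C_i=(\vartheta_i\sigma\star_\sigma)\Psi_0,\qquad \Psi_0\circ(\phi\star)=(\partial_\phi\sigma\star_\sigma)\Psi_0 .
\end{equation}
So $\vartheta_iu$ is the only eigenvalue of $C_i$ on the image of $P_0$ at $\tau=0$. It is algebraic, and hence $u$ converges and continues along the path.

Let $n_i$ be the nilpotent part of $D_i$ on $H_\pm$, and put $\tilde L=e^{u/z}q_1^{n_1/z}q_2^{n_2/z}L$. By \eqref{bounded}, this is a power series in $q$ with a pole of bounded order at $z=0$. It is flat for
\[
\nabla_i\ell=\vartheta_i\ell+z^{-1}\big(\ell C_i-(\vartheta_iu+n_i)\ell\big).
\]
Let $\mc G$ be the module of maps $\ell\colon\mc H\to H_\pm$, with coefficients in $\C\{q\}[[z]]$ at each order in $\tau$, such that $\ell P=\ell$. Formally $\ell=A\tilde L$, where $A=\ell\tilde L^\dagger$ has a pole of bounded order, and
\[
\nabla_i(A\tilde L)=(\vartheta_iA-z^{-1}[n_i,A])\tilde L .
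\]
The $n_i$ commute and are nilpotent. So there is an $m$ such that all iterated derivatives of elements of $\mc G$ lie in $z^{-m}\mc G$. Let $\mc E$ be the module they generate, so that $\mc G\subset\mc E\subset z^{-m}\mc G$.

Each $\mc E/z^j\mc E$ is finitely generated over $\C\{q\}$, and a fixed power of $z$ times $\tilde L$ defines a flat element of its completion. Lemma \ref{conv}, applied to $\nabla_1+\nabla_2$ for all $j$, shows that every coefficient of $\tilde L$ converges.

The bound on the poles of the iterated derivatives persists along the path, by the identity theorem. So $\mc E/z^j\mc E$ extends along the path as a coherent sheaf with a flat connection. Such a sheaf is locally free and its flat sections continue. Thus $L$ continues along the path.

\medskip
\emph{Step 3: proof of (1).}
The operator $e^{-u/z}S_\sigma$ is the unique polynomial $1+O(z^{-1})$ whose product with $e^{u/z}L$ has no pole; uniqueness holds because $\Psi\Psi^\dagger=1$. This is a finite linear system for its coefficients. By Cramer's rule, $S_\sigma$ converges and continues meromorphically.

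The same follows for $\Psi=S_\sigma L$, and for $\sigma$ because $S_\sigma\one=\one+\sigma/z+\cdots$. It then follows for $\bv=\Psi K^{-1}\mathbf u$, and for $\Omega_\sigma^\bv$ by Proposition \ref{loc}(3). Inverting \eqref{transl} gives it for $\Omega_\sigma$.

\medskip
\emph{Step 4: the transformation $U$.}
From now on, objects with index $+$ are continued to the end of the path. There $P_+=P_-$. Put $U=L_-L_+^\dagger$. By \eqref{flat}, it is symplectic, it is independent of $q$ and $\tau$, and $L_-=UL_+$.

By Step 2, the difference $u_+-u_-$ is independent of $q$. It is homogeneous of degree one, so it equals $c\lambda$ for a constant $c$. Thus $U=e^{c\lambda/z}U'$, where $U'(\lambda,z)$ is a Laurent series in $z$, homogeneous of degree zero. Proposition \ref{conj}(1) persists under continuation, and gives
\[
e^c\,U'(\lambda+z,z)=U'(\lambda,z).
\]
The lowest term in $z$ gives $e^c=1$. So $(e^{z\partial_\lambda}-1)U'=0$, and hence $\partial_\lambda U'=0$. Being homogeneous, $U'$ is a degree-preserving Laurent polynomial in $z$.

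We replace $U$ by $U'$ and $\sigma_-$ by $\sigma_-+c\lambda\one$. This changes neither $\Omega_{\sigma_-}$ nor the operator
\[
R=S_{\sigma_-}US_{\sigma_+}^{-1}=\Psi_-\Psi_+^\dagger ,
\]
which has no pole at $z=0$. By \eqref{higgs}, the kernel of $d\sigma$ depends only on $P_0$. So $d\sigma_+$ and $d\sigma_-$ have the same kernel.

\medskip
\emph{Step 5: all genera.}
By Step 1 and Proposition \ref{loc}(3), the identity
\begin{equation}\label{final}
R\,\Omega_{\sigma_+}^{\bv}=\Omega_{\sigma_-}^{R\bv}
\end{equation}
holds for $\bv=\bv_+$. Since the action commutes with translations, it holds in the formal neighbourhood of $\bv_+$. By \eqref{transl}, each coefficient of either side is a rational function of finitely many coefficients of $\bv$. So \eqref{final} holds wherever both sides are defined.

Its $(0,3)$ part shows that $R|_{z=0}$ is an isomorphism of algebras. At $\tau=0$ it therefore identifies the maximal ideals. Hence the coefficient of $\one$ in $R^{-1}\one$ is invertible, and we may take $\bv=R^{-1}\one$. \qed

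\subsection{Proof of Corollary \ref{intro2}}
The constructions of Section \ref{s7} work in families. So all correlators are invariant under the monodromy group of the family of smooth hypersurfaces. Its invariants in $H_+$ and $H_-$ are the ambient and narrow parts. The orthogonal complements are copies of the primitive cohomology of $X$.

Restrict $\tau$ to the invariant subspace. Then $L_\pm$ are equivariant, and hence so are $\sigma_\pm$, $S_{\sigma_\pm}$, $U$ and $R$. The primitive part has a single degree, so $U$ is independent of $z$ on it. There $R$ has neither positive nor negative powers of $z$. Thus the edge terms of $R$ have no primitive component, and the graph sum restricts. \qed

\section{Proof of Proposition \ref{loc}}\label{s5}

\subsection{Localization}
A finite cover of $T$ acts on the domain of a fixed field. Call a component \emph{moving} if the action on it is nontrivial. A moving component is rational and has at most two special points. All the other components, and all special points, map to $M^T$. A \emph{vertex} is a connected component of the union of the non-moving components.

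The vertices give the theories of $F=Y_+,Y_-,Y_0$, twisted by $1/e_T(R\pi_*N_F)$ and weighted by $q_1^aq_2^b$. Here $N_F$ is the bundle in which the omitted coordinates take values. We mark the direct sum of these three theories by a prime. Its state space is $\mc H$.

Let the superscript ``mov'' denote the contribution of those fixed loci on which the markings with a displayed $\psi$ lie on moving components. Define
\begin{align*}
(\alpha,\bt(z))&=(\alpha,t)+\cc{\frac{\alpha}{-z-\psi}}^{\rm mov}_0,\\
(\alpha,A(z)\beta)&=(\alpha,\beta)+\cc{\frac{\alpha}{-z-\psi},\beta}^{\rm mov}_0,\\
(\alpha\otimes\beta,V(z,z'))&=\cc{\frac{\alpha}{-z-\psi},\frac{\beta}{-z'-\psi}}^{\rm mov}_0 .
\end{align*}
Each $\psi$ here has nonzero weight, so these are power series in $z,z'$. Let $\mf m$ be the ideal generated by $\tau$ and the positive powers of $q_1,q_2$. By Lemma \ref{degrees} and stability, the coefficients of $\bt$, $A-1$ and $V$ lie in $\mf m$, and those of $\pr_-\bt$ lie in $q_2\mf m$. A vertex in $Y_-$ has weight $q_2^{2-2g-n}$. So $\bt$ is a legitimate background for the primed theory. Let $S'$ and $\Omega'$ be its fundamental solution and ancestor theory at $\bt$.

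Smoothing a node between a vertex and a moving component has nonzero weight. So a fixed locus is the fibre product, over copies of $\delta$, of the fixed loci obtained by cutting any set of such nodes. Each cut node contributes $\mf e/(-\psi-\psi')$ to the inverse Euler class, with the same isotropy factors as in the splitting axiom. By Proposition \ref{cycles} and Lemma \ref{diag}, its contribution is the contraction of the contributions of the pieces.

To compute $\Omega_{g,n}$, cut around the vertices which survive stabilization to $\overline{\mc M}_{g,n}$. What remains are rational trees of three kinds: tails, trees containing one of the $n$ markings, and trees with two attaching nodes. Summing over them gives $\bt$, $A$ and $V$ respectively. By \eqref{KM}, $\Omega$ is therefore a sum over stable graphs with $\Omega'$ at the vertices, and with
\[
\mc R=[S'A]_+\ \text{ at the legs},\qquad \mc V=[(S'(z)\otimes S'(z'))V]_{++}\ \text{ at the edges}.
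\]

We identify these series from genus zero. For a power series $a$, \eqref{two} gives
\[
(\alpha,a(-z))+\cc{\frac{\alpha}{z-\psi},a(\psi)}'_0=\big(S'(z)\alpha,[S'a]_+(-z)\big).
\]
Localize $(S(z)\alpha,\beta)$. The first marking lies either on a moving component or on a vertex. The two cases give the two terms on the left, with $a=A\beta$. Thus $S=\mc R^\dagger S'$. Both $S$ and $S'$ are symplectic by \eqref{two}, so $\mc R=S'S^{-1}$ is symplectic.

Next localize the two-point function in \eqref{two}. If both markings lie on one vertex we get the primed two-point function. The other fixed loci give $(S'(z)\alpha\otimes S'(z')\beta,\mc V(-z,-z'))$, by the same calculation at each marking. Applying \eqref{two} to both theories, we obtain
\[
\mc V(z,z')=\frac{1-\mc R(z)\mc R(z')^*}{z+z'} .
\]
We have proved that
\begin{equation}\label{Rloc}
\mc R\,\Omega=\Omega',\qquad \mc R=S'S^{-1}\in1+\mf m\,{\rm End}(\mc H)[[z]].
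\end{equation}

The operator $S'$ is block diagonal, so $P=\mc R^{-1}\pr\,\mc R$ has no pole. The theory $\Omega'$ is a direct sum, and $K\mc R^{-1}$ takes the image and kernel of $\pr$ to those of $P_0$. So $K\Omega$ is a direct sum as well, and $\mc RK^{-1}$ takes $\Omega^P$ to the summand $\Omega'_\pm$ of $\Omega'$.

\subsection{Removing the twist}
We use the quantum Riemann--Roch theorem. It says that the quantization of $\Delta$ takes the twisted total descendant potential of $Y_\pm$ to the untwisted one, up to a scalar factor and a shift of the centre of expansion. For $X$ this is Tseng's orbifold form \cite{Ts} of the theorem of Coates--Givental \cite{CG}.

For $Y_-$, a power of the normal line bundle is a power of $\olog$. Chiodo's formula \cite{Ch} writes the twisting class as the exponential of a sum of $\psi$-classes, boundary classes and $\kappa$-classes. By the splitting axiom the first two give $\Delta$, and by the unit axiom the $\kappa$-classes shift the centre, exactly as in \cite{CZ}. The weight $q_2^{2-2g-n}$ rescales the centre, by the dilaton equation.

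A quantized operator acts on the expansions at corresponding points of the Lagrangian cones by the graph sum of Subsection \ref{action}; see \cite[Section 5]{CI}. The expansion of the untwisted theory at a point of its cone is of the form $(S_\sigma,\Omega^\bv_\sigma)$; see \cite[Appendix 2]{CG}. After absorbing the Novikov weights in $\sigma$, we conclude that for suitable $\sigma$ and $\bv$ the operator
\[
\mc R_\Delta=S_\sigma\,q_1^{-D_1/z}q_2^{-D_2/z}\,\Delta\,(S'_\pm)^{-1}
\]
has no pole at $z=0$ and takes $\Omega'_\pm$ to $\Omega_\sigma^\bv$. Here
\[
\sigma\equiv D_1\log q_1+D_2\log q_2-(y\log y-y)\pmod{\mf m},
\]
up to the normalizations in Subsection \ref{phases}. Put $\Psi=\mc R_\Delta\,\pr\,\mc R$. Then $L=S_\sigma^{-1}\Psi$, and (3) follows.

The product of $\Omega_\sigma^\bv$ is $\alpha\star_\sigma\beta\star_\sigma\bv(0)^{-1}$. So the direct factor ${\rm im}\,P_0$ of $(\mc H,\star)$ has a unit $e$, which proves (1). Comparing this product with \eqref{higgs} gives
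\[
\partial_\phi\sigma=\Psi_0\phi\star_\sigma\bv(0)^{-1}.
\]
This proves the surjectivity required of a chart.

Finally, the character $\epsilon=\det\cdot\chi^{-1}$ of $\Gamma$ has finite order, by \eqref{CY}. So the product of its values on the monodromies of any field is $1$. At $\tau=0$ the operator $L$ therefore preserves the decomposition of the sectors by the value of $\epsilon$. The factorization $L=S_\sigma^{-1}\Psi$ is unique, so $S_\sigma$ preserves this decomposition too. Hence $\sigma|_{\tau=0}$ lies in the sectors with $\epsilon=1$. These have integral age, and their even classes have integral degree. Thus $\sigma$ is a chart. \qed

\section{Proof of Proposition \ref{conj}}\label{s6}

Throughout this section $\tau=0$.

\subsection{Shift operators}
Let $\Theta=q_1^{-D_1/z}q_2^{-D_2/z}\Delta$, acting on all of $\mc H$. For $k\in\mathbb Z$ put
\[
m_k=\Theta(\lambda)^{-1}\Theta(\lambda+kz),\qquad \mathbb S_k=S(\lambda)\,m_k\,S(\lambda+kz)^{-1}.
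\]
By \eqref{gamma}, the restriction of $m_k$ to $H_F$ is
\begin{equation}\label{mk}
q_F^{\,k}\prod\frac{\prod_{j<mk}\big(y+(f+j)z\big)}{\prod_{j<0}\big(y+(f+j)z\big)} .
\end{equation}
The outer product runs over the normal line bundles of $F$, with Chern class $y$, weight $m$ and age $f$. The monomial $q_F$ is $\prod_iq_i^{-\partial_\lambda D_i|_F}$. By definition,
\begin{equation}\label{shift}
L_\pm(\lambda)\,\mathbb S_k=L_\pm(\lambda+kz),\qquad \mathbb S_{k+l}(\lambda)=\mathbb S_k(\lambda)\,\mathbb S_l(\lambda+kz).
\end{equation}

\begin{lemma}\label{seidel}
There is an integer $c$, independent of $k$, such that $\lambda^c(\lambda+kz)^c\,\mathbb S_k$ has entries in $\C[\lambda,z,q_1^{\pm1},q_2^{\pm1}]$.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{Ir1}. Let a second copy of $\C^*$ act on $E_k$, rotating $\PP^1$ with tangent weight $z$ at $0$ and acting trivially on the fibre over $0$. Then $T\times\C^*$ acts on the fibres over $0$ and $\infty$ through $T$, with parameters $\lambda$ and $\lambda+kz$.

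Consider fields in $E_k$ of genus zero and of degree one over $\PP^1$, with two markings. Insert $\mf e\alpha$ in the fibre over $0$ and $\mf e\beta$ in the fibre over $\infty$, where $\alpha,\beta\in\bigoplus_FH_F$. By Theorem \ref{proper}, each invariant is a polynomial in $\lambda$ and $z$. It vanishes when $(1-\frac1d)a+\frac bd$ is large.

A fixed field has one horizontal component, with vertical trees over $0$ and $\infty$. Because of the markings, the horizontal component has exactly two special points, so $\olog$ is equivariantly trivial on it. It is therefore a constant section of some $F\times\PP^1$, with opposite monodromies at its ends. The moduli space of such sections is $\delta$, and their weight is $q_F^k$.

By Lemma \ref{diag}, the trees over $0$ contribute $S(\lambda,z)$. Those over $\infty$ contribute $S(\lambda+kz,-z)^*=S(\lambda+kz,z)^{-1}$. On the horizontal component, the monomial sections of a normal line bundle have weights $y+(f+j)z$, $j\in\mathbb Z$. They vanish at $0$ for $j<0$, and they are regular at $\infty$ for $j\ge mk$. So this component, together with the factors $\mf e$ from its two ends and from the pairing, contributes \eqref{mk}.

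The generating series of our invariants is thus $(\mathbb S_k\,\mf e\beta,\mf e\alpha)$. This formula also shows that the exponents of $q_1,q_2$ are bounded below, so the series is a finite sum. Inverting $\mf e$ requires only a fixed power of the equivariant parameter.
\end{proof}

Part (1) of the proposition follows, with $\mathbb S=\mathbb S_1$.

\subsection{The eigenvalues}
Let $\Lambda=\C[\lambda,q_1^{\pm1},q_2^{\pm1}]$, and let $\mathsf s=\mathbb S_1|_{z=0}$ be the Seidel operator. By \eqref{shift} and Lemma \ref{seidel}, every power $\mathsf s^k$, $k\in\mathbb Z$, has entries in $\lambda^{-2c}\Lambda$. Since $\Lambda$ is noetherian, $\mathsf s$ and $\mathsf s^{-1}$ are integral over $\Lambda$. Hence
\begin{equation}\label{units}
\text{the eigenvalues of $\mathsf s$ and their inverses are integral over $\Lambda$.}
\end{equation}

By \eqref{Rloc},
\[
\mc R(\lambda)\,\mathbb S_1\,\mc R(\lambda+z)^{-1}=S'(\lambda)\,m_1\,S'(\lambda+z)^{-1}.
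\]
The left side is regular at $z=0$, and the right side is block diagonal. At $z=0$, by \eqref{mk}, the block of $F$ is $q_F\big(\prod y^m+O(\mf m)\big)$. Fix a monomial valuation in $q_1,q_2$ which is trivial on $\C(\lambda)$, and extend it to the eigenvalues. The normal weights of the three fixed components add up to $1$, $-1$ and $0$. So the eigenvalues on the three blocks have leading terms
\begin{equation}\label{leading}
\lambda\,q_{Y_+},\qquad -\lambda^{-1}q_{Y_-},\qquad c_0\,q_{Y_0}\quad(c_0\in\C^*).
\end{equation}

On the block of $Y_\pm$ there is only one eigenvalue. Indeed, by \eqref{shift} and Proposition \ref{loc}(2),
\[
\Psi(\lambda)\,\mathbb S_1\,\Psi(\lambda+z)^{-1}=S_{\sigma(\lambda)}\,S_{\sigma(\lambda+z)}^{-1},
\]
where $\Psi^{-1}$ denotes the inverse of $\Psi$ on the image of $P$. The right side is a scalar times a unipotent operator, by \eqref{bounded}. Call the eigenvalue $s_\pm$. By \eqref{leading} it occurs in no other block. So $P_{\pm,0}$ is the spectral projector of $\mathsf s$ for the eigenvalue $s_\pm$.

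Now consider the minimal polynomial of $s_+$ over $\mathbb F$. Its roots are distinct eigenvalues of $\mathsf s$, and their product $\Pi$ lies in $\mathbb F$. By \eqref{units} and the normality of $\Lambda$, the element $\Pi$ is a unit of $\Lambda$. It is thus a constant times a monomial in $q_1,q_2$, and does not involve $\lambda$. If $s_-$ were not among the roots, \eqref{leading} would show that the leading term of $\Pi$ contains the factor $\lambda$.

Hence $s_+$ and $s_-$ are conjugate over $\mathbb F$, and so are their spectral projectors. \qed

\section{Virtual Cycles and Compactness}\label{s7}

\subsection{Virtual cycles}\label{s71}
Let $\mc Y$ be a smooth Deligne--Mumford stack with a function $w$. A \emph{$w$-space} is a quasi-smooth derived Deligne--Mumford stack $\mc M\to\mc Y$ of finite type, together with a homotopy $w|_{\mc M}\simeq0$. The homotopy makes the pair $\mc M\to\mc Y$ map to the pair $0\to\mathbb A^1$. On relative tangent complexes we obtain $\mathbb T_{\mc M/\mc Y}\to\mc O[-1]$. This is a cosection, that is, a linear function $\mf s$ on the bundle stack $\mf E=h^1/h^0(\mathbb T_{\mc M/\mc Y})$. Products and torus fixed loci of $w$-spaces are again $w$-spaces.

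Given $Y'\to\mc Y$, let $\mc M'$ be the classical fibre product, and form the deformation to the normal cone of $\mc M'\to Y'$, with parameter $\varepsilon$. By functoriality, $w/\varepsilon$ extends to this space and restricts to $\mf s$ on the normal cone. If $w=0$ on $Y'$, then the normal cone lies in $\{\mf s=0\}$. In that case we define
\[
[\mc M]_\xi=0^!_{\mf s}\,{\rm sp}(\xi).
\]
Here sp is specialization to the normal cone, and $0^!_{\mf s}$ is the localized Gysin map of Kiem--Li \cite{KL1}. The cycle is supported on the locus where $\mf s$ vanishes on the whole fibre of $\mf E$.

In homology, $0^!_{\mf s}$ has the following description, as in the appendix of \cite{KL1}. Present $\mf E$ as a quotient of a Hermitian vector bundle. Then $0^!_{\mf s}$ is the intersection with the section $\overline{\mf s}$. This section meets $\{\mf s=0\}$ only where it vanishes, and it plays the role of $\nabla W$ in the gauged Witten equation.

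Fields in a target $Y$ form a derived stack of sections. It is quasi-smooth over the stack of twisted curves. Let $\mc M$ be an invariant open Deligne--Mumford neighbourhood of $\mc M^{\rm c}$ in it, of finite type and containing no unstable critical field. Applying $W$ to a field gives a point of $R\Gamma(C,\olog)$. The composite
\[
R\Gamma(C,\olog)\xrightarrow{\ \rm res\ }\C^n\longrightarrow R\Gamma(C,\omega)[1]\xrightarrow{\ \rm tr\ }\C
\]
is canonically null-homotopic, and the last two arrows compose to the sum of the coordinates. So $\mc M\to(IY)^n$ is a $w$-space.

Let $\Sigma$ be the divisor of markings. The cosection is induced by $dW\colon H^1(C,TY(-\Sigma))\to H^1(C,\omega)$, where $TY$ is twisted in the same way as the fields. By Serre duality it vanishes exactly at critical fields. This defines the cycles of Section \ref{s3}.

\begin{proof}[Proof of Proposition \ref{cycles}]
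(1) Both sp and $0^!_{\mf s}$ commute with proper push-forward and Gysin pull-back \cite{KL1,CKL}. Normal cones commute with products. So does $0^!_{\mf s}$; in homology, which is all we use, this is immediate from its description by $\overline{\mf s}$.

(2) A field on a nodal curve is a field on the cut curve whose two values match, and it is stable exactly when the pieces are. The residue trivializations on the two branches differ by a sign, so matching means that the values lie in $\delta$. The trace map, and hence the homotopy, is compatible with normalization. The claim follows from compatibility with Gysin pull-back.

(3) Intersections with the principal divisors $\varepsilon$ and $w/\varepsilon$ commute on the deformation space of $V$. Hence
\[
{\rm sp}(\xi)={\rm div}(\mf s)\cap{\rm sp}[V]\quad\text{in }A_*(\{\mf s=0\}).
\]
By homotopy invariance, ${\rm sp}[V]$ is rationally equivalent in $\mf E$ to a combination of cycles $[\mf E|_{V'}]$, with $V'$ integral. So it suffices to show that $0^!_{\mf s}({\rm div}(\mf s)\cap[\mf E|_{V'}])=0$. This is clear if $\mf s$ vanishes over $V'$.

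Otherwise we may blow up $V'$ so that $\mf s$ maps onto $\mc O(-D)\subset\mc O$ for a Cartier divisor $D$. Let $\mf K$ be the kernel of this surjection. Then ${\rm div}(\mf s)=[\mf K]+[\mf E|_D]$. By the definition in \cite{KL1}, the map $0^!_{\mf s}$ sends these two cycles to $-[D]$ and $[D]$.

(4) If $Y'$ is smooth and $w=0$ on it, the derived fibre product $\mc M\times_{\mc Y}Y'$ is a $0$-space over a point. Its cosection is then absolute, and $[\mc M]_{[Y']}$ is its usual cosection localized cycle. The localization formula for such cycles is due to Chang--Kiem--Li \cite{CKL}. The global resolutions needed there exist because the universal curve has a relatively ample line bundle. For a torus of rank two, we apply the formula to generic one-parameter subgroups. The proofs of (1) and (3) apply to any $w$-space.
\end{proof}

\subsection{Proof of Theorem \ref{proper}}
For the Fermat quintic, compactness is due to \cite{CLLL1}; a stability condition similar to ours appears in \cite{CJR}. We give a direct proof. It suffices to treat $E_k$, since the other moduli spaces are closed in those of $E_k$.

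The total degree of $\mc P$ bounds the number of components of $C$. It then bounds the degrees of all the line bundles on each component. So $\mc M^{\rm c}$ is of finite type. We verify the valuative criterion, allowing finite base change. This also shows that the automorphism groups are finite, since they are affine by the ampleness of $\mc P$.

Normalizing the generic fibre and marking the preimages of its nodes, we may assume that it is smooth. The pair $(h,\eta)$ defines a finite map on the coarse space of the critical locus. So if $(h,\eta)$ extends over a semistable model of the coarse curve, the map to that coarse space extends too, by normality. The twisted curve and the field then extend uniquely, by \cite{AV}. We therefore only have to extend $(h,\eta)$. If $\eta$ is identically $0$ or $\infty$, this is the valuative criterion for stable maps to $B$. Assume otherwise.

\medskip
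\emph{Existence.}
Choose a semistable model on which $h$ extends, and on which the markings and the zeros and poles of $\eta$ form disjoint sections of the smooth locus. Temporarily mark all of these sections. Let $\varpi$ be a uniformizer. In a local frame of $h^*\mc L\otimes\olog^r$, the section $\eta$ is then a unit times a monomial. After base change, toric blow-ups resolve its indeterminacies and preserve semistability. They pull $\olog$ back to $\olog$.

At a temporary marking $v=0$ we now have
\[
\eta=({\rm unit})\,v^{i+r}\varpi^j(dv/v)^r=({\rm unit})\,v^i\varpi^j(dv)^r,\qquad (i+r)j\ge0 .
\]
The generic curve has no isotropy at this point. So either $i>0$, or $\nu$ vanishes there and $i\le-dr<-r$. In both cases $i$ and $i+r$ have the same sign, so $ij\ge0$. Thus $\eta$ still has no indeterminacy when the temporary markings are forgotten.

Suppose that $\mc P$ has non-positive degree on a component of the central fibre. This component is rational, has at most two special points, and is contracted by $h$. Moreover, either $\eta\equiv0$ on it or $\eta$ has no zero on it. So $\eta$ or $\eta^{-1}$ is regular in a neighbourhood of the component. Contract the component. The map $h$ descends, and the regular section extends over the image point by normality. After finitely many contractions the field is stable.

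\medskip
\emph{Uniqueness.}
Let $C_1$ and $C_2$ be stable extensions, and let $\rm ord$ be the valuation along a component of the central fibre of $C_1$. At this valuation, a local generator of $\olog$ on $C_2$ vanishes to some order $\kappa\ge0$ as a section of $\olog$ on $C_1$. This is because marked semistable models are log canonical.

The canonical section of $\mc Z$ vanishes to order $\max(0,{\rm ord}\,\eta)$ when computed on $C_1$. It vanishes to order $\max(0,{\rm ord}\,\eta-r\kappa)$ when computed on $C_2$. So a local generator of $\mc Z$ on $C_2$ is also regular on $C_1$ at this valuation. The pull-backs of $\mc O_B(1)$ agree.

It follows that $H^0(C_2,\mc P^m)\subset H^0(C_1,\mc P^m)$ for all $m\ge0$, inside the sections on the generic fibre. By symmetry these spaces are equal. Since $\mc P$ is ample on both models, $C_1=C_2$. \qed

\end{document}
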